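# The cubic Schrödinger equation with additive space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the Wick-ordered cubic Schrödinger equation on the circle, forced by space-time white noise. The nonlinearity may be focusing or defocusing, the noise has any strength, and the initial datum is any function in $L^2$. The full sequence of spectral truncations converges in law, and the limit does not depend on the shape of the cutoff. As an application we prove the Gordon–Haus law for the timing jitter of a soliton train driven by white noise.

## 1. Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure, and write $u=\sum u_ne^{inx}$. We regard $L^2(\mathbb T;\mathbb C)$ as a real Hilbert space and let $W$ be a cylindrical Wiener process on it. We study

$$du=-i\big(\partial_x^2u+\gamma\mathcal N(u)\big)dt+\sqrt\varepsilon\,dW,\qquad \mathcal N(u)=(|u|^2-2\|u\|_{L^2}^2)u.\tag{1}$$

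This is the periodic form of the standard model of an amplified optical fibre. Subtracting the mass amounts to removing a phase independent of $x$. Debussche and Gautier [DG], who study timing jitter on the line, note that white noise is the noise mainly considered in optics, but that they cannot handle it.

The best previous results on the circle are the following.

* Cheung and Mosincat [CM] proved global well-posedness when the noise is smoothed by a Hilbert–Schmidt operator on $L^2$.
* Forlano, Oh and Wang [FOW] proved local well-posedness with noise $\langle\partial_x\rangle^{-\alpha}dW$, for every $\alpha>0$. They explain that $\alpha=0$ is critical, and leave it open even locally in time.
* Deya [D] recently proved convergence of the Galerkin scheme for the *unforced, defocusing* equation with white noise as initial datum. His proof rests on complete integrability, whose conserved quantities the forcing destroys.

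We solve the problem with $\alpha=0$, globally in time and in law. Integrability is not used.

A *filter* is an even function $\varphi:\mathbb R\to[0,1]$ that vanishes outside $[-1,1]$, is Lipschitz on $[-1,1]$, and equals $1$ near $0$. Let $\Pi_N$ be the multiplier $\varphi(n/N)$. The sharp projection $P_N$ is an example. Let $u^N$ solve (1) with $\mathcal N(u)$ replaced by $\Pi_N\mathcal N(\Pi_Nu)$ and with $u^N(0)=u_0$.

**Theorem 1.** *Let $\gamma\in\mathbb R$, $\varepsilon>0$, $u_0\in L^2$, $T<\infty$ and $s>1/2$.*

*(a) The pairs $(u^N,W)$ converge in law in $C([0,T];H^{-s})^2$. The law of the limit $(u,W)$ does not depend on the filter.*

*(b) The limit solves (1). That is, $W$ is a Wiener process for the filtration of $(u,W)$, and for every $n$*
$$u_n(t)=u_n(0)+in^2\!\int_0^tu_n\,dt'-i\gamma\lim_{K\to\infty}\int_0^t\mathcal N(P_Ku)_n\,dt'+\sqrt\varepsilon\,W_n(t).$$
*The limit exists in $L^p(\Omega;C[0,T])$ for all $p<\infty$.*

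*(c) For $t>0$, the law of $u(t)$ has a density with respect to the law of $\sqrt\varepsilon W(t)$. Its $L^p$ norm is at most $\exp\big((p-1)\|u_0\|_{L^2}^2/(2\varepsilon t)\big)$ for $1<p<\infty$.*

For the application take $\gamma=1$. Let $\Psi>0$ be an even, nonconstant, periodic solution of $\Psi''+\Psi^3=A^2\Psi$, that is, a dnoidal soliton train. The noiseless solution is $e^{-i\nu t}\Psi$, where $\nu=A^2-2\|\Psi\|_{L^2}^2$. The operator $L_-=-\partial_x^2+A^2-\Psi^2$ has ground state $\Psi$, so it is positive on odd functions. Let $\Xi$ be the odd solution of $L_-\Xi=\Psi'$, and define the arrival time
$$\mathbf Y=-\langle e^{i\nu T}u(T),\Xi\rangle/\langle\Psi',\Xi\rangle .$$
A pulse displaced by $x_0$ gives $\mathbf Y=x_0+O(x_0^2)$. On the line one has $\Xi=-x\Psi/2$, and $\mathbf Y$ is the linearized centre of mass.

**Theorem 2 (Gordon–Haus law).** *Let $u_0=\Psi$. As $\varepsilon\to0$, $\mathbf Y/\sqrt\varepsilon$ converges in law to a centred Gaussian of variance*
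$$\big(\tfrac13T^3\|\Psi'\|_{L^2}^2+T\|\Xi\|_{L^2}^2\big)\big/\langle\Psi',\Xi\rangle^2 .$$

We do not claim pathwise uniqueness, and we do not treat the real line.

Dividing $u$ by $\sqrt\varepsilon$ and replacing $\gamma$ by $\varepsilon\gamma$, we assume $\varepsilon=1$ until Section 7. Put $z_n=e^{-in^2t}u_n$. Both theorems rest on the following estimate.

**Proposition 3.** *There is an absolute $\delta_0>0$ with the following property. Let $\|u_0\|_{L^2}\le N^{\delta_0}$ and*
$$\Gamma=\prod_{j=1}^m\psi_j(z(s_j)),\qquad 0<s_j\le T,$$
*where each $\psi_j$ is a $1$-Lipschitz function of the modes $|n|\le N^{1/2}$, bounded by $1$. For any two filters and any two cutoffs in $[N,2N]$, the values of $\mathbb E\Gamma$ differ by $O(N^{-1/20})$. The constant depends only on $m$, $T$, the filters and a bound for $|\gamma|$.*

**Method.** On time steps of length $N^{-c}$, with $c$ small, we control the linearized flow and polynomial observables by Gaussian concentration (Section 3). Iterating these bounds pathwise would lose exponentially in the number of steps. Expectations lose only polynomially (Section 4). We then remove interactions between distant frequencies by a normal form, after which the cutoff has no time to influence the low modes (Section 5).

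We use time normal forms as in [GKO] and random tensor bounds as in [DNY, BLNV]. The cancellation in Lemma 7 is analogous to the cancellation of irregular chains in [DH]. That the truncated dynamics carries white noise to white noise is observed in [FOW].

## 2. Finite-dimensional systems

Let $\delta>0$ be small and $N$ large. Put
$$\lambda=N^\delta,\qquad\beta=\tfrac12-\delta .$$
Exponents $C$ are absolute, and in particular independent of $\delta$. Implicit constants may depend on $\delta$, on moment exponents, and on the quantities listed in Proposition 3. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$. An event holds *w.o.p.* if its complement has negligible probability.

Divide $[0,T]$ into *steps* of equal length $\tau\sim\lambda^{-C_0}$. The absolute constant $C_0$ is fixed in Section 3, and $\delta$ is small in terms of it. The divisor bound gives
$$\sup_{\sigma}\sum_{0<|k|,|l|\lesssim N}\langle\sigma+2kl\rangle^{-1}\lesssim\lambda.\tag{2}$$

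Let $E$ be the real Euclidean space of the modes $|n|\le2N$. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|\cdot\|$ for operator norms. Let $\mathbb J$ be multiplication by $-i$, and put $X_H=\mathbb J\nabla H$. A *quadruple* is $\mathbf n=(n_1,n_2,n_3,n_4)=(n+k,n+k+l,n+l,n)$. Define
$$H_a(t,z)=\frac14\sum_{\mathbf n:\,kl\ne0}a(\mathbf n)e^{-2iklt}z_{n_1}\bar z_{n_2}z_{n_3}\bar z_{n_4}.$$
A drift is *admissible* if
$$b=b'+b'',\qquad b'=X_{H_a},\qquad b''_n=-i(c_n|z_n|^2+t^2w_n)z_n,$$
with real coefficients satisfying $|a|,|c_n|\lesssim1$ and $|w_n|\lesssim\log^2N$. We require $a$ to be invariant under $n_1\leftrightarrow n_3$, under $n_2\leftrightarrow n_4$, and under exchange of these two pairs. It may change from step to step.

Such a drift is Hamiltonian and tangent to spheres. Hence
$$dz=b(t,z)\,dt+dB,\qquad z(0)=u_0\in E,$$
has a global solution, where $B$ is standard Brownian motion in $E$. We always assume $|u_0|\le\lambda$. The truncation of (1) at $M\le 2N$ has this form, with
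$$\varphi_n=\varphi(n/M),\qquad a=\gamma\prod_j\varphi_{n_j},\qquad c_n=-\gamma\varphi_n^4,\qquad w=0.$$
Its modes outside $E$ evolve linearly.

Let $\mu_t$ be the centred Gaussian measure on $E$ with covariance $t\,\mathrm{Id}$. Wick products at time $t$ refer to $\mu_t$.

**Lemma 4.** *If $z(t_0)$ has law $\mu_{t_0}$, then $z(t)$ has law $\mu_t$ for $t\ge t_0$. For the solution started at $u_0$, the law of $z(t)$ is $h_t\mu_t$, where*
$$\|h_t\|_{L^p(\mu_t)}\le\exp\big((p-1)|u_0|^2/(2t)\big).\tag{3}$$
*For any vector-valued $d$-linear form $q$,*
$$\big\|:\!q(z(t),\dots,z(t))\!:\big\|_{L^p(\Omega)}\lesssim(1+|u_0|)^d|q|.\tag{4}$$

*Proof.* Approximate the diffusion by alternating the flow of $b$ with Brownian increments. The flow preserves every $\mu_v$, which gives the first claim.

By Nelson's hypercontractivity theorem, adding an independent $\mu_{v'-v}$ variable is a contraction on densities from $L^{1+cv}(\mu_v)$ to $L^{1+cv'}(\mu_{v'})$. The translate of $\mu_v$ by $u_0$ has norm $e^{c|u_0|^2/2}$ in the first space. Let $v\to0$ and take $c=(p-1)/t$ to get (3).

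For (4), apply Hölder's inequality and (3) with exponent $1+t/(1+|u_0|)^2$. Then use the chaos bound $\|:\!q\!:\|_{L^{p}(\mu_t)}\le C_d(pt)^{d/2}|q|$. ∎

A *Wick field* of degree $d\geq1$ is a finite list of sums
$$Q(t,z)=\sum_{\mathbf p}q_{\mathbf p}e^{i\Omega_{\mathbf p}t}:\!z^{\mathbf p}\!:,\qquad\Omega_{\mathbf p}\in\mathbb Z,\quad|\Omega_{\mathbf p}|\le N^{21}.$$
Here $z^{\mathbf p}$ runs over ordered products of $d$ of the variables $z_n,\bar z_n$. Summing also over the list, put
$$[\![Q]\!]^2=\sum|q_{\mathbf p}|^2\langle\Omega_{\mathbf p}\rangle^{-1}.$$

Since $kl\neq0$, the polynomial $H_a$ is harmonic and equals its Wick ordering. For a Wick polynomial $F$ we have $DF\cdot X_{H_a}=-2i(\partial F\cdot\bar\partial H_a-\bar\partial F\cdot\partial H_a)$. Wick's product formula therefore gives
$$DF\cdot X_{H_a}=-2i\sum_{j,j'}\frac{(j-j')(2t)^{j+j'-1}}{j!\,j'!}:\!(\partial^j\bar\partial^{j'}F)\cdot(\bar\partial^j\partial^{j'}H_a)\!:.\tag{5}$$
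It is essential that the terms with $j=j'$ vanish.

**Lemma 5.** *For any filter and $|n|\le M/4$,*
$$\Sigma_M(n):=\sum_{kl\ne0}\frac{\varphi_{n+k}^2\varphi_{n+l}^2\varphi_{n+k+l}^2}{kl}=-\frac{\pi^2}3+O\Big(\frac{\langle n\rangle\log^2M}M\Big).$$

*Proof.* Let $n=0$ and $j=-k-l$. The terms with $j\ne0$ cancel on symmetrization, because $\frac1{kl}+\frac1{lj}+\frac1{jk}=0$. The others give $-\sum_{k\ne0}\varphi_k^4/k^2=-\pi^2/3+O(1/M)$.

Shifting by $n$ changes a numerator by $O(|n|/M)$, unless one of $k,l,k+l$ is within $|n|$ of $\pm M$. Each of these $O(|n|)$ exceptional values contributes $O(M^{-1}\log M)$. ∎

## 3. One time step

Fix a step $I=[t_0,t_0+\tau]$, and let $I'=[t_0,t]\subset I$. We place $I$ in a time circle of length $2\pi$. Write $\hat F(\omega)=\int e^{-i\omega t}F\,dt$ for $\omega\in\mathbb Z$, and $\|\cdot\|_s$ for Sobolev norms on this circle.

Let $\mathcal A$ be multiplication by $A(t)=1_{I'}Db(t,z(t))$. Choose a smooth periodic function $\ell$ equal to $t-t_0$ on $[t_0,t_0+1]$, and put
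$$2\pi\,\mathcal IF=\hat F(0)\ell(t)+\sum_{\omega\ne0}\hat F(\omega)\frac{e^{i\omega t}-e^{i\omega t_0}}{i\omega}.$$
On $I$ this is integration from $t_0$. It maps $H^{-\beta}$ into $H^{1-\beta}\subset H^\beta\cap C^0$, even if the entries of its Fourier matrix are replaced by their absolute values.

**Proposition 6.** *Given a fixed number of Wick fields $Q$ of degree at most $5$, there is a stopping time $\vartheta\in I$, equal to $t_0+\tau$ w.o.p., such that for $t_0<t\le\vartheta$:*

*(a) $\max_n|z_n|\le4\lambda^2$ on $I'$, and $\|1_{I'}Q(\cdot,z)\|_{-\beta}\lesssim\lambda^C[\![Q]\!]$.*

*(b) On $H^\beta$ we have $\|\mathcal{IA}\|\lesssim\lambda^C$ and $\|(\mathcal{IA})^2\|\le\frac12$.*

By (b), the solution of $y'=Db\,y+F$ on $I'$ is the restriction of $\sum_j(\mathcal{IA})^j(y(t_0)+\mathcal I1_{I'}F)$. This extension satisfies
$$\sup|y|+\|y\|_\beta\lesssim\lambda^C\big(|y(t_0)|+\|1_{I'}F\|_{-\beta}\big).\tag{6}$$
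Our bound on $\mathcal{IA}$ gains nothing from the shortness of the step. Its square is small because of a cancellation. Until $C_0$ is chosen, all exponents $C$ are independent of it.

### Frozen coefficients

A *flattening* of a tensor is the matrix obtained by dividing its indices into rows and columns. Suppose $\mathbf U_{i a_1\dots a_d j}$ has dimensions at most $N^C$, and every flattening with $i$ a row index and $j$ a column index has norm at most $\eta$. Then, for $x$ with law $\mu_{t_0}$,
$$\Big\|\,\big\|\textstyle\sum_a\mathbf U_{\cdot\, a_1\dots a_d\,\cdot}:\!x_{a_1}\cdots x_{a_d}\!:\big\|\,\Big\|_{L^p}\lesssim(\log N)^{d/2}\eta.\tag{7}$$
For $d$ independent Gaussian vectors and $p=1$, this is the iterated noncommutative Khintchine inequality [BLNV, Theorem 2.4]. The Wick version follows from $d$ applications of the Maurey–Pisier inequality $\mathbb E\|F-\mathbb EF\|\le\frac\pi2\mathbb E\|DF(x)x'\|$, where $x'$ is an independent copy of $x$. Hypercontractivity gives all $p$.

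Put $A_\sigma(x)=\int_{I'}e^{-i\sigma t}Db'(t,x)\,dt$.

**Lemma 7.** *There is a closed set $\mathcal K\subset\{\max|x_n|\le\lambda\}$, with $\mu_{t_0}(\mathcal K^c)$ negligible, such that if $\operatorname{dist}(x,\mathcal K)\le2\lambda^2$, then for all $I'$ and all $\sigma,\sigma'\in\mathbb Z$,*
$$\|A_\sigma(x)\|\lesssim\lambda^C,\qquad\|A_\sigma(x)A_{\sigma'}(x)\|\lesssim\lambda^C\tau^{1/2}.$$

*Proof.* The first bound follows from Schur's test and (2).

For the second, replace the exponentials by sines and cosines. Then $A_\sigma(x)=\mathbb J\mathbf T(x,x,\cdot,\cdot)$ for a real, symmetric, traceless $4$-tensor $\mathbf T$. In the coordinates $z_n,\bar z_n$, its entries are bounded by a constant times $\sum_\pm e(2kl\pm\sigma)$, where $e(s)=\min(\tau,1/|s|)$. It has three kinds of flattenings.

* *One index against three.* Three indices determine the fourth, so the squared norm is $\lesssim\sup_\sigma\sum_{k,l}e(2kl+\sigma)^2\lesssim\lambda\tau$.
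* *A pair $z\bar z$ against a pair $z\bar z$.* The matrix is block diagonal in $k$ or in $l$. Schur's test gives $O(\log N)$.
* *A pair $zz$ against a pair $\bar z\bar z$.* The matrix is block diagonal in $n_1+n_3$, and $4kl=(n_2-n_4)^2-(n_1-n_3)^2$. Schur's test gives $\sup_s\sum_je(j^2/2-s)\lesssim\tau^{1/2}$.

Call the first and third kinds *small*. Expand the matrix $\mathbf T(x,x)\mathbb J\mathbf T'(x,x)$ in Wick products. Since both tensors are traceless, the kernels are bounded multiples of
$$\sum_m\mathbf T_{iabm}(\mathbb J\mathbf T')_{mcdj},\qquad\sum_{m,b}\mathbf T_{iabm}(\mathbb J\mathbf T')_{mbdj},\qquad\sum_{m,a,b}\mathbf T_{iabm}(\mathbb J\mathbf T')_{mbaj}.$$
A flattening of such a contraction is bounded by the product of flattenings of the factors. The summed indices may be put in the columns of the first factor and the rows of the second, or the other way round.

For the first kernel, the first choice gives a small factor unless both flattenings are two against two. In that case the other choice makes both small. For the last kernel both factors are small. For the middle kernel the first choice gives a small factor, except for the flattening $(ia\,|\,dj)$.

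In this remaining case the entry is $\operatorname{tr}(R\mathbb JR')$, with symmetric matrices $R=\mathbf T_{ia\cdot\cdot}$ and $R'=\mathbf T'_{\cdot\cdot dj}$. By transposition, this trace vanishes if either matrix commutes with $\mathbb J$. So only the antilinear parts of $R$ and $R'$ contribute, and these give flattenings of the third kind.

Thus (7) applies with $\eta\lesssim\lambda^C\tau^{1/2}$. To get a bound uniform over shifts $x+x'$ with $|x'|\le2\lambda^2$, expand the Wick products and join the indices carrying $x'$ to the column index $j$.

Finally, take a union bound over $|\sigma|,|\sigma'|\le N^{10}$ and over an $N^{-10}$-net of endpoints of $I'$. For larger $|\sigma|$ we have directly $\|A_\sigma\|\lesssim\lambda^4N^{-8}$. ∎

**Lemma 8.** *Suppose that $\operatorname{dist}(z(t_0),\mathcal K)\le2\lambda^2$, that $\max|z_n|\le4\lambda^2$ on $I'$, and that*
$$\|e^{-i\omega t}1_{I'}dz_n\|_{-3/4}\le\tau^{1/4}\quad\text{for all }n\text{ and all }|\omega|\le N^{20}.\tag{8}$$
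*If $C_0$ is large, then Proposition 6(b) holds on $I'$.*

*Proof.* Let $x=z(t_0)$ and $\zeta=1_{I'}(z-x)$. Integration by parts and (8) give
$$|\hat\zeta_n(\omega)|\lesssim\tau^{1/4}\langle\omega\rangle^{-1}\quad(|\omega|\le N^{20}),\qquad\|\zeta_n\|_{1/4}\lesssim\tau^{1/4}.$$
In particular the higher frequencies of $\zeta_n$ have $L^2$ norm $O(\tau^{1/4}N^{-5})$.

Hence each monomial in $1_{I'}(Db'(z)-Db'(x))$ has Fourier coefficient $\lesssim\lambda^3\tau^{1/4}(\langle\sigma\pm2kl\rangle^{-1}+N^{-5})$. The term $Db''$ contributes $O(\lambda^4\tau)$. By Schur's test and (2), $\|\hat A(\sigma)-A_\sigma(x)\|\lesssim\lambda^C\tau^{1/4}$.

The $H^{1/4}$ bound also gives the crude estimate $\|\hat A(\sigma)\|\lesssim N^3\langle\sigma\rangle^{-1/4}$. Interpolate between these bounds and Lemma 7, with weight $16\delta$ on the crude estimate:
$$\|\hat A(\sigma)\|\lesssim\lambda^C\langle\sigma\rangle^{-4\delta},\qquad\|\hat A(\sigma)\hat A(\sigma')\|\lesssim\lambda^C\tau^{1/8}\langle\sigma\rangle^{-4\delta}\langle\sigma'\rangle^{-4\delta}.$$
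The scalar kernel $\langle\omega-\omega'\rangle^{-4\delta}$ is Hilbert–Schmidt from $H^\beta$ to $H^{-\beta}$, and the Fourier matrix of $\mathcal I$ has scalar entries. So, as maps from $H^\beta$ to $H^{-\beta}$, we have $\|\mathcal A\|\lesssim\lambda^C$ and $\|\mathcal{AIA}\|\lesssim\lambda^C\tau^{1/8}$. ∎

### Proof of Proposition 6

Add to the given fields all the fields $e^{-i\omega t}b'_n$ with $|\omega|\le N^{20}$. By (2), these have $[\![\cdot]\!]\lesssim\lambda$. For each nonzero field $Q$ of degree $d$, and $0\le j\le d$, define
$$F_{Q,j}(t)=\frac{1_{[t_0,t]}\nabla^jQ(\cdot,z)}{\lambda^{C_1(d-j+1)}\tau^{1/2}[\![Q]\!]}\in H^{-\beta+j\delta}.$$
The function $F_{Q,d}$ is deterministic. It has norm at most $1$ if $C_1$ is large, since $\|1_{I'}e^{i\Omega t}\|_{-s}^2\lesssim\tau\langle\Omega\rangle^{-2s}$ for $0<s<1/2$.

Let $\mathcal F$ consist of the $F_{Q,j}$ with $j<d$, together with
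$$\lambda^{-3}\tau^{-1/2}e^{-i\omega\,\cdot}1_{[t_0,t]}dB_n\in H^{-3/4},\qquad|\omega|\le N^{20}.$$
Put
$$\Theta(t)=\min\Big\{2,\ \max\Big(\lambda^{-2}\operatorname{dist}(z(t_0),\mathcal K),\ \max_{F\in\mathcal F}\sup_{t'\le t}\|F(t')\|\Big)\Big\}.$$
We view these as functions of $z(t_0)$ and of the noise on $I$. We differentiate in the directions $E\oplus L^2(I;E)$, which shift $z(t_0)$ and $dB/dt$.

*Derivative bound.* Suppose $\Theta(t)<2$. If $C_0$ is large in terms of $C_1$, a continuity argument gives $|z_n|\le4\lambda^2$ and (8). Indeed, $|b_n''|\lesssim\lambda^6$ as long as the first bound holds. So (6) applies to the derivative $y$ of $z$.

It follows that the gradient of $\int_{I'}e^{-i\omega t}f(t,z)\,dt$, for any scalar polynomial $f$, has norm $\lesssim\lambda^C\|e^{-i\omega t}1_{I'}\nabla f\|_{-\beta}$. Square this and sum over $\omega$ and over components, using
$$\sum_\omega\langle\omega\rangle^{-2s}\langle\omega-\omega'\rangle^{-2\beta}\lesssim\langle\omega'\rangle^{-2(s-\delta)}\qquad(\delta<s<\tfrac12).$$
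We obtain $\|DF_{Q,j}\|_{HS}\lesssim\lambda^{C-C_1}\|F_{Q,j+1}\|$.

Now fix $C_1$ large, and then $C_0$. On $\{\Theta(t)<2\}$ we have $\|DF(t')\|_{HS}\le\lambda^{-2}$ for all $F\in\mathcal F$ and $t'\le t$. For the Brownian members of $\mathcal F$ this is immediate. Hence $\Theta(t)$ is globally $\lambda^{-2}$-Lipschitz in these directions.

*Gaussian data.* Let $z(t_0)$ have law $\mu_{t_0}$. By Lemma 4, every $F(t')$ has mean exactly zero.

Suppose $\mathbb E\Theta(t)\le1$. By Gaussian concentration, $\Theta(t)\le3/2$ w.o.p. Let $\tilde F$ be $F(t')$ multiplied by a Lipschitz function of $\Theta(t)$ that equals $1$ on $[0,3/2]$ and vanishes at $2$. Then $\|D\tilde F\|_{HS}\lesssim\lambda^{-2}$ everywhere. Also $\mathbb E\tilde F$ is negligible, because $F(t')$ has polynomially bounded moments.

The Poincaré inequality and concentration now give $\|F(t')\|\le1/4$ w.o.p. The family $\mathcal F$ has polynomial size, and its members have Hölder norms in $t'$ with polynomially bounded moments. A union bound over a net gives $\Theta(t)\le1/2$ w.o.p.

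We have shown that $\mathbb E\Theta(t)\le1$ implies $\mathbb E\Theta(t)\le0.6$. The function $\mathbb E\Theta(t)$ is continuous and initially negligible. So $\mathbb E\Theta(t_0+\tau)\le0.6$.

*The actual data.* The function $\theta(x)=\mathbb E[\Theta(t_0+\tau)\mid z(t_0)=x]$ is $\lambda^{-2}$-Lipschitz. If $t_0>0$, then $\mu_{t_0}(\theta>0.8)\le e^{-c\lambda^4/t_0}$. By (3) with $p=2$, the solution started at $u_0$ satisfies $\theta(z(t_0))\le0.8$ w.o.p. If $t_0=0$, then $\theta(u_0)\le0.6+\lambda^{-1}$.

Concentration in the noise gives $\Theta(t_0+\tau)<1$ w.o.p. Let $\vartheta$ be the first time that $\Theta\ge1$, or $t_0+\tau$ if there is none. ∎

## 4. The gradient of an observable

Let $\Gamma$ be as in Proposition 3. By multilinearity and approximation, we may assume that the $\psi_j$ are smooth with bounded derivatives, and that $\frac12\le\psi_j\le1$. For an admissible drift write
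$$\Gamma_t=\prod_{s_j\le t}\psi_j(z(s_j)),\qquad\mathbb E[\Gamma\mid\mathscr F_t]=\Gamma_tf_t(z(t)),$$
$$V_t=\Gamma_t\nabla f_t(z(t)),\qquad S_t=\Gamma_t\nabla^2f_t(z(t)).$$
Between the times $s_j$, the function $f$ solves the backward Kolmogorov equation. For fixed $N$, local Schauder estimates show that its derivatives grow at most polynomially. This justifies the uses of Itô's formula below.

The bounded martingale $\mathbb E[\Gamma\mid\mathscr F_t]$ has differential $\langle V,dB\rangle$. Hence all moments of $\int_0^T|V|^2dt$ are $O(1)$. Differentiating the backward equation gives
$$dV=-Db^{\top}V\,dt+S\,dB-d\Lambda,\qquad V_T=0.\tag{9}$$
Here $\Lambda$ is a pure jump process, with jumps at the $s_j$. It has total variation at most $m$ and is supported in the modes $|n|\le N^{1/2}$.

By (9), the martingale $\int S\,dB$ is the centred conditional expectation of $\int_0^TDb^\top V\,dt+\Lambda_T$. The Doob and Burkholder inequalities show that $\sup|V|$ and $\int|S|^2dt$ have $L^p$ norms $O(N^C)$. Events of negligible probability can therefore be discarded in the estimates below.

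Suppose $b$ depends smoothly on a parameter $\theta$. Applying Itô's formula to $f^\theta$ along the solution with a nearby parameter gives
$$\partial_\theta\mathbb E\Gamma=\mathbb E\int_0^T\langle V,\partial_\theta b\rangle\,dt.\tag{10}$$

**Lemma 9.** *We have $\mathbb E\int_0^T|S|^2dt\lesssim\lambda^C$, and $\mathbb E|V_t|^2\lesssim\lambda^C$ at the endpoints of steps. For an $E$-valued Wick field $Q$ of degree at most $5$ and a fixed integer $j\geq 0$,*
$$\Big|\mathbb E\int_0^T\langle V,t^jQ(t,z)\rangle\,dt\Big|\lesssim\lambda^C[\![Q]\!].\tag{11}$$

*Proof.* On a step, let $J_t$ be the Jacobian of the flow from $t_0$. It is symplectic, so (6) gives $\|J_t^{-1}\|=\|J_t\|\lesssim\lambda^C$ up to time $\vartheta$. By (9), the process $J^\top V+\int J^\top d\Lambda$, stopped at $\vartheta$, is a martingale with differential $J^\top S\,dB$.

Thus $\mathbb E|V_{t_0}|^2\lesssim\lambda^C(1+\mathbb E|V_t|^2)$ for every $t\in I$. Averaging in $t$ gives $\mathbb E|V_{t_0}|^2\lesssim\lambda^C/\tau$. Itô's isometry then bounds $\mathbb E\int_I|S|^2dt$.

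If $y'=Db\,y+F$ and $y(t_0)=0$, with $F$ adapted, then (9) gives
$$\mathbb E\int_{t_0}^\vartheta\langle V,F\rangle\,dt=\mathbb E\langle V_\vartheta,y_\vartheta\rangle+\mathbb E\int_{t_0}^\vartheta\langle y,d\Lambda\rangle.\tag{12}$$
Apply (6) and Proposition 6(a), and sum over the $O(\lambda^{C_0})$ steps. ∎

The next lemma says that $f$ is insensitive to rotations, although $|z|$ is of order $N^{1/2}$.

**Lemma 10.** *Let $U_t(z)$ be a smooth vector field which, with its derivatives, has polynomial growth. Then*
$$\mathbb E\int_0^T\big|\langle z,U\rangle-t\operatorname{div}U\big|\,dt\lesssim\lambda\Big(\mathbb E\int_0^T|U|^2+|\nabla U|^2\,dt\Big)^{1/2}.\tag{13}$$
*Let $O(t)$ be antisymmetric and $R(t)$ symmetric, both deterministic with bounded operator norm. Then*
$$\mathbb E\int_0^T|\langle V,Oz\rangle|\,dt\lesssim\lambda^C,\qquad\Big|\mathbb E\int_0^T\langle SOz,Rz\rangle\,dt\Big|\lesssim\lambda^CN^{5/6}.\tag{14}$$

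*Proof.* Let $\tilde h_t\mu_t$ be the law of $z(t)$ weighted by $\Gamma_t$, so that $2^{-m}h_t\le\tilde h_t\le h_t$. Put $\mathsf I(t)=\int|\nabla\tilde h_t|^2\tilde h_t^{-1}d\mu_t$.

Because $b$ preserves $\mu_t$, the usual entropy dissipation identity between the $s_j$ reads $\frac d{dt}\int\tilde h\log\tilde h\,d\mu_t=-\mathsf I/2$. By (3) with $p=1+t/\lambda^2$, this entropy lies between $-1$ and $O(\lambda^2/t)$. Hence
$$\int_t^T\mathsf I\,dt'\lesssim\lambda^2/t,\qquad\text{and so}\qquad\int_0^Tt^2\,\mathsf I\,dt\lesssim\lambda^2.\tag{15}$$

Write $\mathsf dU=\langle z,U\rangle-t\operatorname{div}U$. Gaussian integration by parts gives $\int(\mathsf dU)^2d\mu_t\le\int(t|U|^2+t^2|\nabla U|^2)\,d\mu_t$. Apply this to $\tilde h^{1/2}U_1$, where $|U_1|\le1$:
$$\int(\mathsf dU_1)^2\tilde h\,d\mu_t\lesssim t+t^2\mathsf I+t^2\int|\nabla U_1|^2\tilde h\,d\mu_t .$$
Let $\eta$ be the square root on the right of (13). Put $\varrho=(|U|^2+\eta^2)^{1/2}$ and $U_1=U/\varrho$. Then $|\nabla U_1|\lesssim|\nabla U|/\eta$ and $|\mathsf dU|\le\varrho|\mathsf dU_1|+t|\nabla U|$. Cauchy–Schwarz and (15) prove (13).

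The field $U=O^\top\nabla f$ has zero divergence. With Lemma 9, this gives the first bound in (14).

For the second, put $X=\langle Oz,\nabla f\rangle$, so that
$$\langle\nabla^2f\,Oz,Rz\rangle=\langle\nabla X,Rz\rangle-\langle ORz,\nabla f\rangle .$$
The set where $t<1/N$ or $|X|\ge N^{1/3}$ has $dt\otimes\mathbb P$ measure $\lesssim\lambda^CN^{-1/3}$. Since $|z|^2\le\lambda^CN$ w.o.p., this set contributes $O(\lambda^CN^{5/6})$ to (14), by Cauchy–Schwarz.

Off this set, the last term of the identity contributes $O(\lambda^CN^{1/2})$. For the first term, let $\tilde X$ be $X$ truncated at $\pm N^{1/3}$. Integration by parts and (4) give
$$\int\langle\nabla\tilde X,Rz\rangle\tilde h\,d\mu_t=\int\tilde X\Big(\frac{:\!\langle Rz,z\rangle\!:}{t}-\langle Rz,\nabla\log\tilde h\rangle\Big)\tilde h\,d\mu_t=O\big(\lambda^CN^{5/6}(t^{-1}+\mathsf I^{1/2})\big).$$
By (15) on dyadic intervals, integration over $[1/N,T]$ costs only $O(\lambda\log N)$. ∎

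## 5. Proof of Proposition 3

Fix a filter and a cutoff $M\in[N,2N]$. We deform the drift, through admissible drifts, into one whose low modes depend on neither choice. Each stage changes $\mathbb E\Gamma$ by $O(\lambda^CN^{-1/16})$. Taking $\delta=\delta_0$ small then proves the proposition.

### Stage 1: removing distant interactions

Set
$$\kappa=N^{1/4},\qquad r=N^{15/16},\qquad L=(\kappa r)^{1/2}=N^{19/32},\qquad[k]=(\kappa^2+k^2)^{1/2}.$$
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r\le\rho\le N^2$, keep $c_n$ fixed and take
$$\alpha(k,l)=\gamma\chi\Big(\frac{[k][l]}{\kappa\rho}\Big),\qquad a_\rho=\alpha\prod_j\varphi_{n_j},\qquad w_n=4\sum_{kl\ne0}\frac{a_\rho^2-a_{N^2}^2}{kl}.$$
At $\rho=N^2$ this is the original drift. A dot denotes $\partial/\partial\log\rho$. Put
$$g=\frac{i\dot\alpha}{2kl},\qquad\mathsf G=H_{g\prod\varphi_{n_j}},\qquad G=X_{\mathsf G},\qquad \mathsf K=D\mathsf G\cdot b .$$
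Then $\mathsf G$ is real and harmonic, $\dot b=\partial_tG-it^2\dot wz$, and $DG\,b-Db\,G=X_{\mathsf K}$. Itô's formula for $\langle V,G\rangle$, with (9) and (10), gives
$$\begin{aligned}\frac{\partial\,\mathbb E\Gamma}{\partial\log\rho}={}&-\langle V_0,G(0,u_0)\rangle+\mathbb E\int\langle G,d\Lambda\rangle\\&-\mathbb E\int\langle S,DG\rangle\,dt-\mathbb E\int\langle V,X_{\mathsf K}+it^2\dot wz\rangle\,dt.\end{aligned}\tag{16}$$

Split $g=g^\flat+g^\sharp$, where $g^\flat$ is the part with $\min(|k|,|l|)\le\kappa$, and split $\mathsf G$ and $G$ accordingly. On the support of $g$ we have $|kl|\gtrsim r$ and $\max(|k|,|l|)\gtrsim L$. On that of $g^\sharp$ we have $|kl|\gtrsim L^2$. For $0<|k|\le\kappa$, the function $g(k,\cdot)$ is supported in $|l|\sim\rho$, and
$$|g|+\rho|\partial_lg|\lesssim(|k|\rho)^{-1}.\tag{17}$$
Consequently
$$\sum|g|^2\lesssim\frac1r,\qquad\sum|g^\sharp|^2\lesssim\frac\lambda{L^2},\qquad\sum_{k+l=d}|g|\lesssim\frac\lambda{L+|d|}.\tag{18}$$
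With $v_n=\varphi_ne^{in^2t}z_n$ and $\varrho_k(n)=v_{n+k}\bar v_n$, we can write
$$\mathsf G^\flat=\frac12\sum_{0<|k|\le\kappa}\sum_{n,n'}g(k,n'-n)\,\varrho_k(n)\overline{\varrho_k(n')}.\tag{19}$$
We now bound the terms of (16).

**Boundary terms.** Cauchy–Schwarz gives
$$|G(0,u_0)|\lesssim|u_0|^3\sum_k\sup_{|l|\ge|k|}|g|\lesssim\lambda^4/L.$$
By (4) and (18), the modes $|n|\le N^{1/2}$ of $G$ have $L^2(\Omega)$ norm $\lesssim\lambda^C(N^{1/2}/r)^{1/2}$. Both bounds suffice.

**The Itô term.** By (4) and (18), $\mathbb E|DG^\sharp|^2\lesssim\lambda^CN/L^2=\lambda^CN^{-3/16}$. So Lemma 9 handles $G^\sharp$.

For $G^\flat$, write $g(k,l)=\int_{\mathbb T}\hat g_k(y)e^{-ily}dy$. The function $\hat g_k$ is real, and (17) gives $\|\hat g_k\|_{L^1}\lesssim(|k|r)^{-1}$. By (19),
$$\mathsf G^\flat=\frac12\sum_k\int\hat g_k(y)\Big|\sum_ne^{iny}\varrho_k(n)\Big|^2dy .$$
The real and imaginary parts of the inner sum have the form $q=\frac12\langle R(t)z,z\rangle$, with $R$ Hermitian and $\|R\|\le2$. Since $S$ is symmetric and $\mathbb JR$ is antisymmetric,
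$$\langle S,DX_{q^2}\rangle=2\langle S\,\mathbb JRz,Rz\rangle .$$
By (14), the total contribution is $\lesssim\lambda^CN^{5/6}/r=\lambda^CN^{-5/48}$.

**The term $D\mathsf G\cdot b''$.** This multiplies each monomial of $\mathsf G$ by a signed sum of the quantities $c_{n_j}|z_{n_j}|^2+t^2w_{n_j}$. The time frequency remains $-2kl$. Apart from powers of $t$, its Wick components satisfy
$$[\![\cdot]\!]^2\lesssim\lambda N\sum|g|^2/|kl|\lesssim\lambda N/r^2.$$
We conclude by (11), since $[\![X_F]\!]\lesssim[\![F]\!]$.

It remains to treat $D\mathsf G\cdot b'$. By (5), it has Wick components of degrees two, four and six.

**Degree two.** The terms $(j,j')=(2,1)$ and $(1,2)$ sum to
$$4t^2\sum_n\Big(\sum_{kl\neq0}\frac{a_\rho\dot a_\rho}{kl}\Big):\!|z_n|^2\!:.$$
The corresponding vector field is $-it^2\dot wz$, which cancels exactly in (16).

**Degree four.** Only $(j,j')=(2,0)$ and $(0,2)$ occur. The monomials are $:\!z_pz_{p'}\bar z_n\bar z_{n'}\!:$ with $p+p'=n+n'$, and their conjugates. By (18), their coefficients are $t$ times $O(\lambda/(L+|n-n'|))$.

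Consider first the terms with nonzero time frequency, and those with $n=n'=p=p'$. By (2) they have $[\![\cdot]\!]^2\lesssim\lambda^CN/L^2$, so (11) applies.

The other terms have $\{p,p'\}=\{n,n'\}$ and $n\ne n'$. Their vector field is $(-i\omega_nz_n)_n$, where
$$\omega_n=t\sum_{n'\ne n}D_{nn'}(|z_{n'}|^2-2t),\qquad D_{nn'}\in\mathbb R,\qquad\sum_{n'}D_{nn'}^2\lesssim\lambda^2/L .$$
By (4) and a net in time, $\sup_{t,n}(|\omega_n|+|\nabla\omega_n|)\le\lambda^CL^{-1/2}$ w.o.p. The field $U=(i\omega_n(\nabla f)_n)_n$ has zero divergence, because $\omega_n$ does not depend on $z_n$. Hence (13) and Lemma 9 bound this contribution by $O(\lambda^CL^{-1/2})$.

**Degree six.** This component consists of the top-degree coefficients of $D\mathsf G\cdot b'$. We show that it has $[\![\cdot]\!]^2\lesssim\lambda^CN^{-1/8}$, which suffices by (11).

For $\mathsf G^\sharp$, fix its quadruple and sum over the quadruple of $b'$ using (2). This gives $[\![\cdot]\!]^2\lesssim\lambda N\sum|g^\sharp|^2\lesssim\lambda^2N^{-3/16}$.

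For $\mathsf G^\flat$ we need a cancellation. We may assume $\rho\lesssim N$, since otherwise $\mathsf G^\flat=0$. Write
$$H_{a_\rho}=H^1-\frac12\sum_{n,p}\alpha(0,p-n)|v_n|^2|v_p|^2+\frac\gamma4\sum_n|v_n|^4,$$
where $H^1$ is the same sum as $H_{a_\rho}$ without the restriction $kl\ne0$. The last term is treated like $b''$. Note that $|\nabla\alpha|\lesssim1/\kappa$.

The middle term rotates $v_n$ at the rate $2\varphi_n^2\sum_p\alpha(0,p-n)|v_p|^2$. Only the difference of the rates at $n$ and $n+k$ acts on $\varrho_k(n)$. By (17) and (19), for each $k$ we get $O(N^3)$ monomials, with coefficients $O(1/(\kappa r))$ and frequencies $\gtrsim|k|r$. Thus $[\![\cdot]\!]^2\lesssim\lambda N^3/(\kappa^2r^3)=\lambda N^{-5/16}$.

Finally, the derivative of $\sum_ng(k,n'-n)\varrho_k(n)$ along $X_{H^1}$ is
$$\sum_{p_1-p_2+p_3-p_4=k}\mathsf c\;v_{p_1}\bar v_{p_2}v_{p_3}\bar v_{p_4},\qquad\mathsf c=\frac i2\sum_{j=1}^4(-1)^{j+1}\alpha(k_j,l_j)\,g(k,n'-q_j)\,\varphi^2_{p_j'}.$$
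Here $p_j'=p_j+(-1)^jk$, and $(k_j,l_j)$ are the parameters of the quadruple obtained by replacing $p_j$ with $p_j'$. Also $q_j=p_j'$ for odd $j$, and $q_j=p_j$ for even $j$. To obtain $D\mathsf G^\flat\cdot X_{H^1}$, multiply by $\overline{\varrho_k(n')}$, sum over $k$ and $n'$, and take the real part.

For each $j$, the resulting monomial has time frequency
$$\Omega=-2k_jl_j+2k(q_j-n').$$
For fixed $k$ and $p_j$, the sum of $\langle\Omega\rangle^{-1}$ over the other indices is $O(\lambda N)$. To see this, use (2) when $k_jl_j\ne0$, and sum first in $n'$ when $k_jl_j=0$.

The monomials with some $p_j$ within $|k|$ of $\pm M$ therefore contribute $\lesssim\lambda N\sum_k|k|(kr)^{-2}$ to $[\![\cdot]\!]^2$, which suffices.

For the other monomials, the four values $\alpha(k_j,l_j)$ differ by $O(|k|/\kappa)$. If any of them is nonzero, then $\min(|k_j|,|l_j|)\lesssim(\kappa N)^{1/2}$. So the $p_j$ form two pairs of opposite sign, each at distance $O((\kappa N)^{1/2})$. By (17) and the Lipschitz bound on $\varphi$,
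$$|\mathsf c|\lesssim\frac1{|k|r}\Big(\frac{|k|}\kappa+\frac{(\kappa N)^{1/2}}r\Big).$$
It follows that
$$[\![\cdot]\!]^2\lesssim\lambda\frac{N^2}{r^2}\Big(\frac1\kappa+\frac{\kappa N}{r^2}\Big)\lesssim\lambda N^{-1/8}.$$

Thus (16) is $O(\lambda^CN^{-1/16})$. Integrating in $\log\rho$ brings us to $\rho=r$, where interacting modes are at distance at most $4r$.

### Stage 2: localization

Number the steps $0,\dots,J-1$, and put $K_j=N^{1/2}+(J-j)\lambda r$. Then $K_0\lesssim\lambda^Cr=o(N)$. On step $j$ we delete from $a_r$ all quadruples not contained in $[-K_j,K_j]$. We do this by linear interpolation, one step at a time, starting from the last.

When step $j$ is treated, the later steps have already been modified. So $V$ at the end of step $j$ is supported in $|n|\le K_{j+1}$, as is $\Lambda$. The derivative $F$ of the drift is supported in $|n|>K_j-4r$.

Each factor $\mathcal{IA}$ moves supports by at most $4r$. Hence the first $\lfloor\lambda/5\rfloor$ terms of the series for $y$ vanish on $|n|\le K_{j+1}$. By Proposition 6, the rest of the series is $O(N^C2^{-\lambda/10})$. By (10) and (12), the change in $\mathbb E\Gamma$ is negligible.

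### Stage 3: the frequency shift

The modes $|n|\le K_0$ now form a closed system, in which every filter factor equals $1$. For these $n$ we have $\sum a_r^2/(kl)=0$, by oddness in $k$. Lemma 5 gives
$$w_n=-4\gamma^2\Sigma_M(n)=\tfrac43\pi^2\gamma^2+O(\lambda^Cr/N).$$
Interpolate these $w_n$ to the constant $\frac43\pi^2\gamma^2$. By (10) and the first bound in (14), this changes $\mathbb E\Gamma$ by $O(\lambda^CN^{-1/16})$. The resulting closed system depends on neither $M$ nor $\varphi$. ∎

## 6. Proof of Theorem 1

Summing Proposition 3 over dyadic $N$ shows that the expectations $\mathbb E\Gamma$ converge, at rate $N^{-1/20}$, to limits independent of the filter. It remains to prove tightness and to identify the equation.

Fix $n$, and let $b^K$ be the drift with sharp cutoff $K\ge16\langle n\rangle^2$. Let $b$ be the drift of $z^N$, and suppose $\varphi=1$ on $[-c,c]$. Let $R$ be one of
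$$b_n^{K'}-b_n^K\quad(K\le K'\le\min(2K,cN)),\qquad b_n-b_n^K\quad(cN/4\le K\le cN).$$
We claim that, uniformly in $N$ and $n$,
$$\Big\|\int_s^tR(t',z^N)\,dt'\Big\|_{L^p}\lesssim K^{-1/6}|t-s|^{1/8}.\tag{20}$$

**A bound with a loss.** We have $R=(X_{H_{\tilde a}})_n$, where the relevant quadruples satisfy $\max(|k|,|l|)\sim K$. Thus $R=\partial_tG_n$, with coefficients $g=i\tilde a/(2kl)$ that satisfy
$$\sum|g|^2\lesssim1/K,\qquad\sum_{k+l=d}|g|\lesssim\lambda/K.$$
Itô's formula gives
$$\int_s^tR\,dt'=G_n\Big|_s^t-\int_s^tDG_n\,dB-\int_s^tDG_n\cdot(b'+b'')\,dt'.$$
By (4), all terms except the one with $b'$ are $O(K^{-1/2})$ in $L^p$. Expand that term by (5).

* The quintic part has $[\![\cdot]\!]^2\lesssim\lambda/K$, by (2).
* The cubic part has coefficients $O(\lambda/K)$, and only $O(K)$ of its terms have zero frequency. So $[\![\cdot]\!]^2\lesssim\lambda^C/K$.
* The linear part is $-4it^2z_n\sum a\tilde a/(kl)$. The sum is $\gamma^2$ times a difference of two sums from Lemma 5, so it is $O(\lambda K^{-1/2})$.

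Proposition 6(a), summed over the steps, now bounds the left side of (20) by $O(N^{C\delta}K^{-1/2})$, for every small $\delta$.

**Removing the loss.** Let $p$ be even, and put $N_0=K^A$ with $A=A(p)$ a large integer. If $N\le N_0$, choosing $\delta$ small gives the bound $O(K^{-1/3})$.

If $N>N_0$, expand the $p$th moment as an integral of correlations of $R$ at $p$ times. Multiply $R$ by $\chi(|P_{2K}z|^2/K^2)$. By (4), the error is smaller than any power of $K$, uniformly in $N$. The truncated functions have $C^1$ norms $O(K^C)$ and depend only on modes up to $2K$.

By Proposition 3, replacing $N$ by $N_0$ changes these correlations by $O(K^{Cp}N_0^{-1/20})$. This is $O(K^{-p})$ for large $A$. So the bound $O(K^{-1/3})$ holds for all $N$. Interpolating with the bound $O(K|t-s|)$, which follows from (4), proves (20).

**Conclusion.** Sum (20) over dyadic $K$ and apply Kolmogorov's criterion. For $16\langle n\rangle^2\le K\le cN$ we obtain
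$$\Big\|z_n^N-z_n^N(0)-B_n-\int_0^\cdot b_n^K(t,z^N)\,dt\Big\|_{L^p(\Omega;C^{1/10})}\lesssim K^{-1/6}.\tag{21}$$
By (4), the $n$th component of a drift with cutoff $O(\langle n\rangle^2)$ is $O(\langle n\rangle^2)$ in $L^p$. Therefore, for all $N$ and $n$,
$$\|z_n^N\|_{L^p(\Omega;C^{1/10})}\lesssim\langle n\rangle^2,\qquad\|z_n^N(t)\|_{L^p}\lesssim1.$$
A net in time gives $\|\sup_t|z_n^N|\|_{L^p}\lesssim\langle n\rangle^\eta$ for every $\eta>0$. This proves tightness in $C([0,T];H^{-s})$. The observables $\Gamma$ determine the law, so $z^N$ converges in law.

Inequality (21) passes to any limit point $(z,B)$ of $(z^N,B)$. So does the independence of the future increments of $B$ from the past. Returning to $u$, with $dW_n=e^{in^2t}dB_n$, we obtain (b).

The equation expresses $W$ as a measurable function of $u$. Hence the joint limit is unique, which proves (a). Finally, (3) passes to the limit by duality against bounded continuous functions, which proves (c). ∎

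## 7. Proof of Theorem 2

Let $U=e^{-i\nu t}\Psi$. We first show that $(u(T)-U(T))/\sqrt\varepsilon$, tested against a smooth function, converges in law to $y(T)$ tested against the same function, where
$$dy=-i\big(\partial_x^2y+D\mathcal N(U)y\big)dt+dW,\qquad y(0)=0.$$

Take $N=\lceil\varepsilon^{-1/\delta_0}\rceil$. The process $u/\sqrt\varepsilon$ has unit noise and coupling constant $\varepsilon$, and its initial norm is at most $N^{\delta_0}$ for small $\varepsilon$. By (4), the modes of the test function above $N^{1/2}$ contribute negligibly. So Proposition 3 allows us to replace $u$ by its sharp Galerkin approximation at level $N$.

Since $U$ is smooth, the noiseless Galerkin solution approximates it in every Sobolev norm faster than any power of $N$. Let $Z$ be that solution in the variables $z$, and let $b$ be the Galerkin drift. Then $Y=(z^N-Z)/\sqrt\varepsilon$ solves
$$dY=Db(Z)Y\,dt+dB+\big(\tfrac12\sqrt\varepsilon\,D^2b(Z)(Y,Y)+\varepsilon\,b(Y)\big)dt .$$
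For small $\eta>0$ use the norm
$$\|Y\|_*=\sup_{n,\ \omega\in\mathbb R,\ t\le T}\Big(|Y_n(0)|+\langle\omega\rangle^{-\eta}\Big|\int_0^te^{-i\omega t'}dY_n\Big|\Big).$$
We need three facts.

* Gaussian tails and a union bound give $\|B\|_*\le N^\eta$ with probability tending to $1$.
* The operator $Db(Z)$ is bounded on $\ell^\infty$, uniformly in $N$. By Gronwall's lemma, the linear solution map is bounded in $\|\cdot\|_*$.
* The Fourier transform of $1_{[0,t]}Y_n$ is $O(\langle\omega\rangle^{\eta-1}\|Y\|_*)$, so that of a triple product decays like $\langle\omega\rangle^{3\eta-1}$. By the divisor bound, the time integral of the trilinear form associated with $b$ has norm $O(N^{7\eta})$ in $\|\cdot\|_*$.

A continuity argument now shows that $Y$ differs from the solution of the linear Galerkin equation by $O(\sqrt\varepsilon N^{10\eta})$, with probability tending to $1$. This tends to zero for small $\eta$. The linear Galerkin solutions converge to $y$ in $C([0,T];H^{-1})$, since their coefficients are uniformly bounded and converge strongly on $H^{-1}$. This proves the claim.

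Write $y=e^{-i\nu t}(p+iq)$ and $L_+=L_--2\Psi^2$. With independent real cylindrical Wiener processes $W_1,W_2$,
$$dp=-L_-q\,dt+dW_1,\qquad dq=\big(L_+p+4\langle\Psi,p\rangle\Psi\big)dt+dW_2 .$$
Since $L_+\Psi'=0$, $\langle\Psi,\Psi'\rangle=0$ and $L_-\Xi=\Psi'$, we obtain
$$\langle p(T),\Xi\rangle=\langle W_1(T),\Xi\rangle-\int_0^T\langle W_2(t),\Psi'\rangle\,dt .$$
This is a centred Gaussian of variance $T\|\Xi\|_{L^2}^2+\frac13T^3\|\Psi'\|_{L^2}^2$. As $\langle\Psi,\Xi\rangle=0$ by parity, the theorem follows. ∎
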